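\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remk}{Remark}[section]

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Minimizing movements and polyconvex gradient flows]{On the failure of minimizing movements for gradient flows of polyconvex functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth strongly polyconvex integrand with bounded second derivatives, and a smooth periodic initial datum, for which De Giorgi's minimizing movement scheme converges to a function that is not a weak solution of the gradient flow. The minimizer is unique at every step, and the convergence is uniform and requires no subsequence. The same function is a uniform limit of global smooth solutions whose data converge in $C^\infty$. The cause is a cascade in which the classical solution moves a fixed amount of energy to arbitrarily small scales in finite time, at every point. It follows that no weak solution satisfies the energy identity. The examples exist in every dimension $n\ge2$, for systems of at least $30$ equations.
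\end{abstract}

\maketitle

\section{Introduction}

Let $\T^n=\R^n/(2\pi\Z)^n$ carry the normalized Lebesgue measure, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the real inner product and the norm of $L^2(\T^n)$. A smooth function $F$ on the space $\M^{m\times n}$ of real $m\times n$ matrices determines the energy
\[
\E(u)=\int_{\T^n}F(Du)\,dx,\qquad u\colon\T^n\to\R^m,
\]
and its $L^2$-gradient flow
\begin{equation}\label{GF}
\partial_tu=\dv DF(Du).
\end{equation}
All integrands in this paper have bounded derivatives of every order $k\ge2$ and are {\em strongly polyconvex}:
\begin{equation}\label{poly}
F(A)=\frac\nu2|A|^2+G(A,M(A)),
\end{equation}
where $\nu>0$, $G$ is convex, and $M(A)$ is the list of $2\times2$ minors of $A$. Such energies can be minimized by the direct method; see {\sc Ball} \cite{Ba}.

A {\em weak solution} on $[0,T]$ is a function $u\in L^\infty(0,T;H^1)\cap H^1(0,T;L^2)$ that satisfies (\ref{GF}) in distributions. It is weakly continuous in $H^1$, so $\E(u(t))$ is defined for every $t$. The {\em energy inequality} between times $t_1<t_2$ reads
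\begin{equation}\label{EI}
\E(u(t_2))+\int_{t_1}^{t_2}\|\partial_tu\|^2\,dt\le\E(u(t_1)).
\end{equation}
For smooth solutions it is an identity.

The standard way to construct a gradient flow is the {\em minimizing movement scheme} of {\sc De Giorgi} \cite{DG}; see {\sc Ambrosio, Gigli \& Savar\'e} \cite{AGS}. Given a datum $u_0$ and a step $h>0$, one chooses
\begin{equation}\label{MM}
u_j\in\operatorname*{argmin}_{v\in H^1(\T^n;\R^m)}\Big\{\E(v)+\frac1{2h}\|v-u_{j-1}\|^2\Big\},\qquad j=1,2,\dots,
\end{equation}
and sets $u^h(t)=u_j$ for $(j-1)h<t\le jh$. Under (\ref{poly}) the minimizers exist, and $u^h$ converges weakly along a subsequence as $h\to0$. The basic question is whether the limit solves (\ref{GF}). Our main result shows that it need not.

\begin{thm}\label{mainthm}
Let $n\ge2$ and $m\ge30$. There exist a smooth function $F$ of the form (\ref{poly}) on $\M^{m\times n}$ with bounded derivatives of every order $k\ge2$, a trigonometric polynomial $u_0$, a number $\kappa>0$, and a Lipschitz function $\bar u\colon\T^n\times[0,\infty)\to\R^m$, smooth for $t\ne1$, with the following properties.
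\begin{itemize}
\item[(a)] For every sufficiently small $h>0$, each of the problems (\ref{MM}) has exactly one solution. As $h\to0$, the gradients $Du^h$ remain bounded and $u^h\to\bar u$ uniformly on $\T^n\times[0,\infty)$.
\item[(b)] The function $\bar u$ solves (\ref{GF}) for $0\le t<1$, with $\bar u(0)=u_0$, but
\[
|\partial_t\bar u-\dv DF(D\bar u)|=\kappa e^{1-t}\quad\mbox{at every point of }\T^n\times(1,\infty).
\]
\item[(c)] There is a trigonometric polynomial $\phi$ such that, for all small $\epsilon>0$, the flow (\ref{GF}) has a global smooth solution with datum $u_0+\epsilon\phi$. As $\epsilon\to0$, these solutions have bounded gradients and converge to $\bar u$ uniformly on $\T^n\times[0,\infty)$.
\end{itemize}
\end{thm}

The next result describes the singularity at $t=1$. It also shows that the flow has a distinguished solution, which the scheme misses.

\begin{thm}\label{thm2}
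The example in Theorem \ref{mainthm} can be chosen so that the following also hold.
\begin{itemize}
\item[(a)] As $t\uparrow1$, $|D\bar u(x,t)-D\bar u(x,1)|\to\sqrt3$ uniformly in $x$, and
$\lim_{t\uparrow1}\E(\bar u(t))>\E(\bar u(1))$.
\item[(b)] On $[0,1]$, the function $\bar u$ is the only weak solution with datum $u_0$ that satisfies (\ref{EI}) for $t_1=0$ and almost every $t_2$.
\item[(c)] Exactly one global weak solution with datum $u_0$ satisfies (\ref{EI}) for all $t_1<t_2$. It is Lipschitz, is smooth for $t\ne1$, and differs from $\bar u$ at every time $t>1$.
\end{itemize}
\end{thm}

\begin{cor}
For these $F$ and $u_0$, no weak solution on $[0,1]$ satisfies (\ref{EI}) with equality for $t_1=0$ and all $t_2\in(0,1]$.
\end{cor}

\begin{proof}
Such a solution would equal $\bar u$ by Theorem \ref{thm2}(b). Its energy would be continuous in time, contrary to Theorem \ref{thm2}(a).
\end{proof}

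If $F$ is convex, as (\ref{poly}) forces when $n=1$ or $m=1$, the scheme converges to the unique solution; see {\sc Brezis} \cite{Br}. Existence for nonconvex $F$ has been proved under additional structure. {\sc B\"ogelein, Dacorogna, Duzaar, Marcellini \& Scheven} \cite{BDDMS} assume that the functional $\E$ is convex, and {\sc Tang \& Zhang} \cite{TZ} treat a quasimonotone double-well problem. In general, the limit of a time discretization is described by a Young measure, an approach that goes back to {\sc Kinderlehrer \& Pedregal} \cite{KP}. For the existence problem under quasiconvexity or polyconvexity, and its time discretization, see {\sc Evans, Savin \& Gangbo} \cite{ESG} and {\sc Gangbo} \cite{Ga}. As far as we know, it has been open whether (\ref{poly}) makes the limit a weak solution.

The known counterexamples for (\ref{GF}) come from convex integration. Building on {\sc M\"uller \& \v Sver\'ak} \cite{MSv}, {\sc Sz\'ekelyhidi} \cite{Sz} and {\sc M\"uller, Rieger \& \v Sver\'ak} \cite{MRS}, {\sc Yan} \cite{Ya} found strongly polyconvex flows with infinitely many nowhere $C^1$ solutions starting from zero. {\sc Guo, Kim \& Yan} \cite{GKY} obtained such examples, with smooth stationary data, for all $m,n\ge2$. These solutions violate (\ref{EI}), and for their data the scheme returns the smooth solution. They therefore leave open the possibility that the variational flow is well behaved. The oscillations in Theorem \ref{mainthm} are instead created by the classical, energy-decreasing evolution, and we use no convex integration.

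The proof has three parts. In Section \ref{s2} we construct a strongly polyconvex function with a set $\Gamma$ of local minima, within which a periodic gradient can be deformed continuously into a finer copy of itself. In Section \ref{s4} a small perturbation of this function drives the solution through infinitely many such refinements before $t=1$. We make this trajectory unstable, so that its neighbors stop at a small positive scale and keep their oscillations forever. We also arrange that both the flow and the scheme reduce exactly to dynamical systems in the plane. In Section \ref{s5} we show that the discretization error stops the cascade at a scale that tends to zero but is much larger than $\sqrt h$. At such a scale the minimization (\ref{MM}) cannot remove the oscillations, by an inequality proved in Section \ref{s3}. They disappear from the limit function, but they still determine its flux.

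The use of three frequencies with sum zero goes back to {\sc \v Sver\'ak} \cite{Sv1,Sv2}. {\sc Guerra \& Tione} \cite{GT} recently constructed a strongly polyconvex function with a well on a torus in $\M^{6\times2}$, in order to obtain a singular minimizer. Theorem \ref{well} is a variant, for a branched set, of their extension result. Designing a nonlinearity to carry out a prescribed cascade is in the spirit of {\sc Tao} \cite{Tao}. Switching a Fourier mode off once it is extremely small is a device familiar from counterexamples to unique continuation, such as that of {\sc Miller} \cite{Mi}.

We do not decide whether some weak solution exists for every datum. We also do not treat Dirichlet boundary conditions or small values of $m$.

\section{A polyconvex function with a well containing all scales}\label{s2}

Let $n=2$. With the index $j$ taken modulo $3$, define vectors in $\Z^2$ by
\[
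k^0_1=(1,0),\quad k^0_2=(0,1),\quad k^0_3=(-1,-1),\qquad k^{\ell+1}_j=k^\ell_{j+1}-k^\ell_{j+2}.
\]
Then $\sum_jk^\ell_j=0$ and $k_j^{\ell+2}=-3k^\ell_j$. For each $\ell$ the three vectors are pairwise independent, and $\frac23\,3^\ell\le|k^\ell_j|^2\le2\cdot3^\ell$. The unit vectors $\hat k^\ell_j=k^\ell_j/|k^\ell_j|$ depend only on $j$ and on $\ell$ modulo $4$.

We identify $\R^{24}$ with $(\C^3)^4$. A matrix $A\in\M^{24\times2}$ then consists of blocks $A_{p,j}\in\C^2$, where $p$ is always read modulo $4$. Let $\Phi_\ell\colon\T^2\to\R^{24}$ have the components $-ie^{ik_j^\ell\cdot x}/|k_j^\ell|$ in the three positions $(\ell,j)$, and zero elsewhere. The nonzero blocks of $D\Phi_\ell$ are the unit vectors
\[
Z_{\ell,j}(x)=e^{ik^\ell_j\cdot x}\,\hat k^\ell_j .
\]
The maps $\Phi_\ell$ are mutually orthogonal in $L^2$, and $\|\Phi_\ell\|^2=\sum_j|k^\ell_j|^{-2}$.

A matrix with blocks $A_{p,j}=z_{p,j}\hat k^p_j$, where $z_{p,j}\in\C$, will be identified with $z=(z_p)\in(\C^3)^4$. Put
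\[
\Theta=\{\theta\in\C^3\,|\ |\theta_j|=1,\ \theta_1\theta_2\theta_3=1\},\qquad\theta^\sharp_j=\theta_{j+1}\bar\theta_{j+2}.
\]
Let $\Gamma$ be the compact set of all $z$ such that, for some $p$, some $\theta\in\Theta$ and some $a,b\ge0$ with $\frac78\le(a^2+b^2)^{1/2}\le\frac98$,
\[
z_p=a\theta,\qquad z_{p+1}=b\theta^\sharp,\qquad z_{p+2}=z_{p+3}=0.
\]
For such $a,b$, the recursion for the frequencies gives
\begin{equation}\label{inGamma}
aD\Phi_\ell(x)+bD\Phi_{\ell+1}(x)\in\Gamma\quad\forall\,x\in\T^2,\ \ell\ge0.
\end{equation}

The set $\Gamma$ is not a manifold, but it is covered by four manifolds. For $\theta\in\Theta$ consider the complex lines
\[
\Lambda_+(\theta)=\C\theta^\sharp,\qquad\Lambda_-(\theta)=\{y\in\C^3\,|\ y_{j+1}=\theta_jy_{j+2}\ \forall j\}=\C(\theta_3,1,\bar\theta_1),
\]
and define the smooth submanifolds
\[
\N_p=\{z\,|\ z_p=a\theta,\ a>0,\ \theta\in\Theta,\ z_{p\pm1}\in\Lambda_\pm(\theta),\ z_{p+2}=0\}.
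\]
Then $\Gamma\cap\{z_p\ne0\}\subset\N_p$. Let $\Gamma_p$ be the set of $z\in\Gamma$ such that $z_p=a\theta$ with $\theta\in\Theta$ and $a\ge7/(8\sqrt2)$. The four compact sets $\Gamma_p$ cover $\Gamma$. By a {\em null form} we mean a linear combination of $2\times2$ minors.

\begin{lem}\label{expose}
For each $A\in\Gamma_p$ there is a null form $Q_A$ that is positive definite on the tangent space $T_A\N_p$ and satisfies $Q_A(B-A)>0$ for all $B\in\Gamma\setminus\{A\}$.
\end{lem}

\begin{proof}
For $j\ne l$ we have $\det(z_{p,j}\hat k_j^p,z_{p,l}\hat k^p_l)=z_{p,j}z_{p,l}\det(\hat k^p_j,\hat k^p_l)$, and the last determinant is not zero. Hence $\re(c\,z_{p,j}z_{p,l})$ is the restriction of a null form for every $c\in\C$. The same is true of $\re(c\,z_{p,j}\bar z_{p,l})$.

Write $A=z$ and $z_p=a\theta$, and set
\[
Q_0(y)=\re\sum_{j<l}\bar\theta_j\bar\theta_l\,y_{p,j}y_{p,l}.
\]
Let $\Gamma'$ be the union of $\Gamma$ and a small compact neighborhood of $z$ in $\N_p$. Take $z'\in\Gamma'$ and put $y=z'-z$. Since $9\sqrt2/7<1.9$, we have $z_p'=ta\theta'$ with $\theta'\in\Theta$ and $0\le t\le1.9$. Let $S=\re\sum_j\theta_j'\bar\theta_j\le3$. The three numbers $\theta'_j\bar\theta_j$ have product one, so
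\begin{align*}
Q_0(y)&=a^2(t^2S-2tS+3)=a^2\big[3(1-t)^2+t(2-t)(3-S)\big],\\
|y_p|^2&=a^2\big[3(1-t)^2+2t(3-S)\big].
\end{align*}
Thus $Q_0(y)\ge|y_p|^2/20$. Moreover,
\[
\dist(y_{p\pm1},\Lambda_\pm(\theta))+|y_{p+2}|\le C|y_p|.
\]
For small $|y_p|$ this holds because $z'\in\N_p$, and otherwise because $\Gamma'$ is bounded.

Each line $\Lambda_\pm(\theta)$ is spanned by a vector with unimodular entries. So for suitable $c_\pm\in\C$, the null form $Q_\pm(y)=\re(c_\pm y_{p\pm1,1}\bar y_{p\pm1,2})$ equals $|y_{p\pm1}|^2$ whenever $y_{p\pm1}\in\Lambda_\pm(\theta)$. For $y=z'-z$ it follows that $Q_\pm(y)\ge\frac12|y_{p\pm1}|^2-C|y_p|^2$. If $C'$ is large, the form $Q_A=C'Q_0+Q_++Q_-$ therefore satisfies $Q_A(z'-z)\ge\frac12|z'-z|^2$ for all $z'\in\Gamma'$. This gives both assertions.
\end{proof}

We shall use twice the following observation. If $F$ satisfies (\ref{poly}) and $|D^2H|\le\nu/2$, then $F+H$ satisfies (\ref{poly}) with constant $\nu/2$, because $H+\frac\nu4|\cdot|^2$ is convex.

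\begin{thm}\label{well}
There is a smooth function $F_0$ on $\M^{24\times2}$, of the form (\ref{poly}) with some constant $\nu_0>0$ and with bounded derivatives of every order $k\ge2$, such that
\[
F_0=0\quad\mbox{and}\quad DF_0=0\quad\mbox{on }\Gamma,\qquad F_0(0)\le-\tfrac32\nu_0.
\]
\end{thm}

\begin{proof}
Let $\Psi=\sum_p\chi_p\dist^2(\cdot,\N_p)$. Here $\chi_p\ge0$ is a cutoff that equals one near $\Gamma_p$ and is supported in the part of a tubular neighborhood of $\N_p$ where $(A_{p,j})_j\ne0$. Then $\Psi$ is smooth and nonnegative, and $\Psi=0$ on $\Gamma$. For $A\in\Gamma_p$, the kernel of $D^2\Psi(A)$ lies in $T_A\N_p$. After multiplying $Q_A$ by a small positive number, we may therefore assume that $\frac12D^2\Psi(A)+Q_A$ is positive definite on $\M^{24\times2}$.

We claim that, for some $c_A>0$,
\begin{equation}\label{support}
\Psi(Y)-\Psi(X)-D\Psi(X):(Y-X)+Q_A(Y-X)\ge c_A|Y-X|^2
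\end{equation}
for all $X$ near $A$ and all $Y$ near $\Gamma$. If $X$ and $Y$ lie in a small open ball about $A$, this is Taylor's formula. If $X=A$ and $Y\in\Gamma$ lies outside that ball, the left side equals $Q_A(Y-A)$, which has a positive lower bound. A positive bound persists for nearby $X$ and $Y$, and the claim follows.

By compactness, there are a bounded open set $O\supset\Gamma$ and a number $\nu_0>0$ such that (\ref{support}) holds for all $X,Y\in O$, with constant $\nu_0$ and with a null form $Q^X$ taken from a finite list. Put $g=\Psi-\nu_0|\cdot|^2$ and
\[
l_X(Y)=g(X)+Dg(X):(Y-X)-Q^X(Y-X).
\]
Each $l_X$ is an affine function of $(Y,M(Y))$, with coefficients bounded uniformly in $X\in O$. Also $l_X\le g$ on $O$, with equality at $X$. Choose $C_1$ large and then $C_2$ large. The function
\[
\tilde g(Y)=\max\Big\{\sup_{X\in O}l_X(Y),\ C_1|Y|^2-C_2\Big\}
\]
is then a convex function of $(Y,M(Y))$. It equals $g$ on $O$ and $C_1|Y|^2-C_2$ outside a ball.

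The mollifications $\tilde g_\epsilon$ are also convex functions of $(Y,M(Y))$, because $(Y-Z,M(Y-Z))$ is affine in $(Y,M(Y))$ for each $Z$. Take $\chi_O\in C_c^\infty(O)$ equal to one near $\Gamma$, and set
\[
F_0=\nu_0|\cdot|^2+\tilde g_\epsilon+\chi_O(g-\tilde g_\epsilon).
\]
The last term tends to zero in $C^2$, so $F_0$ satisfies (\ref{poly}) with constant $\nu_0$ when $\epsilon$ is small. It equals $\Psi$ near $\Gamma$ and is quadratic outside a ball. Finally, $D\Phi_0$ and its minors have mean zero, and $|D\Phi_0|^2=3$. Jensen's inequality gives $0=\int F_0(D\Phi_0)\,dx\ge\frac32\nu_0+F_0(0)$.
\end{proof}

\section{A G\aa rding inequality and two uniqueness results}\label{s3}

In this section $m,n$ are arbitrary, and $F$ is any smooth function of the form (\ref{poly}) with $D^2F$ and $D^3F$ bounded. The arguments are of a known type; compare {\sc Dafermos} \cite{Daf} and {\sc Koumatos \& Spirito} \cite{KS}. We include them because we need the dependence of the constant on $D^2v$. Write
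\[
R(A,B)=F(A+B)-F(A)-DF(A):B.
\]

\begin{lem}\label{garding}
For $v\in C^2(\T^n;\R^m)$ and $\varphi\in H^1(\T^n;\R^m)$,
\[
\int_{\T^n}R(Dv,D\varphi)\,dx\ge\frac\nu8\|D\varphi\|^2-C_*\|D^2v\|_{L^\infty}^2\|\varphi\|^2,
\]
where $C_*$ depends only on $F$ and on a bound for $\|Dv\|_{L^\infty}$.
\end{lem}

\begin{proof}
A subgradient of $G$ at $(A_0,M(A_0))$ provides a vector $b_0$ such that $R(A_0,B)\ge\frac\nu2|B|^2+b_0\cdot M(B)$ for all $B$. No term linear in $B$ appears, since $R(A_0,B)=O(|B|^2)$. We also have $|R(A,B)-R(A_0,B)|\le C|A-A_0||B|^2$. A partition of unity therefore gives a smooth function $b(A)$ with
\[
R(A,B)\ge\frac\nu4|B|^2+b(A)\cdot M(B)\quad\forall\,A,B.
\]
For smooth $\varphi$, each minor of $D\varphi$ has the form $\partial_k(\varphi^i\partial_l\varphi^j)-\partial_l(\varphi^i\partial_k\varphi^j)$. Integration by parts and density give
\[
\Big|\int_{\T^n}b(Dv)\cdot M(D\varphi)\,dx\Big|\le C\|D^2v\|_{L^\infty}\|\varphi\|\,\|D\varphi\|.
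\]
Young's inequality completes the proof.
\end{proof}

\begin{cor}\label{step}
Let $v\in C^2(\T^n;\R^m)$ satisfy $v-u_{j-1}=h\dv DF(Dv)$ and $2C_*h\|D^2v\|^2_{L^\infty}<1$. Then $v$ is the unique minimizer in (\ref{MM}).
\end{cor}

\begin{proof}
Replacing $v$ by $v+\varphi$ changes the functional by $\int R(Dv,D\varphi)\,dx+\|\varphi\|^2/(2h)$, which is positive for $\varphi\ne0$.
\end{proof}

\begin{lem}\label{ws}
Let $v$ be a smooth solution of (\ref{GF}) on $\T^n\times[0,T]$. Let $u$ be a weak solution with $u(0)=v(0)$ that satisfies (\ref{EI}) for $t_1=0$ and almost every $t_2$. Then $u=v$.
\end{lem}

\begin{proof}
Put $z=u-v$ and
\[
\mathcal R(t)=\int_{\T^n} R(Dv,Dz)\,dx=\E(u)-\E(v)+\langle v_t,z\rangle .
\]
The equations for $z$ and $v_t$ give
\[
\langle v_{tt},z\rangle-\langle z_t,v_t\rangle=\int_{\T^n}\big[DF(Du)-DF(Dv)-D^2F(Dv)Dz\big]:Dv_t\,dx\le C\|Dz\|^2.
\]
Hence, for almost every $t$,
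\begin{align*}
\mathcal R(t)&\le\int_0^t\big(-\|u_t\|^2+\|v_t\|^2+2\langle v_t,z_t\rangle+C\|Dz\|^2\big)\\
&=\int_0^t\big(-\|z_t\|^2+C\|Dz\|^2\big).
\end{align*}
Add the inequality $C'\|z(t)\|^2\le\int_0^t(\|z_t\|^2+C'^2\|z\|^2)$, with $C'$ large. Lemma \ref{garding} yields $\|z(t)\|_{H^1}^2\le C\int_0^t\|z\|_{H^1}^2$, and so $z=0$.
\end{proof}

\section{The cascade and the main construction}\label{s4}

We now take $n=2$ and $m=30$, and write $u=(\xi,\eta,w)\in\C^2\times\C\times\R^{24}$. The component $w$ carries the oscillations. The amplitude $\tau$ of $\eta$ sets their scale, and the component $\xi$ records the step size.

Fix an even smooth function $\chi\colon\R\to[0,1]$ that equals one on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. Fix also $\beta\in C^\infty(\R)$ with
\[
\beta=0\ \mbox{ on }(-\infty,\tfrac52],\qquad\beta''>0\ \mbox{ on }(\tfrac52,\infty),\qquad\beta(3)\le\tfrac1{16}.
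\]
The construction depends on an integer $s_0\ge3$, which will be taken large.

\subsection{A two-parameter family of maps}
Write $q=(\tau,\zeta)\in\R^2$ and $r=\tau-1$. Let
\[
\Sigma=\{q\,|\ \tau\le1,\ \zeta=0\},\qquad\Pi=\big([\tfrac12,3]\times[-\tfrac1{16},\tfrac1{16}]\big)\setminus\Sigma.
\]
On $\R^2\setminus\Sigma$ define the smooth functions
\begin{gather*}
d=\begin{cases}\chi(\zeta/r)\,r+(1-\chi(\zeta/r))\,|\zeta|&\mbox{if }r>0,\\ |\zeta|&\mbox{if }r\le0,\end{cases}\\
s=s_0+\chi(d)/d,\qquad\rho=1+\beta(\tau)+\zeta.
\end{gather*}
Then $d=r$ for $|\zeta|\le r/2$, and $d=|\zeta|$ for $r\le|\zeta|$. By homogeneity, $|D^kd|\le C_kd^{1-k}$. Also,
\begin{equation}\label{ds}
\tfrac12\max\{r,|\zeta|\}\le d\le\max\{r,|\zeta|\},\qquad\max\{s_0,1/d\}\le s\le s_0+1/d.
\end{equation}

Consider a smooth function of $q\in\Pi$, and possibly of other variables. We call it {\em tame} if it and each of its derivatives are bounded by $Cs(q)^k$ for some $C$ and $k$. We call it {\em flat} if it and each of its derivatives are bounded by $C_ks(q)^{-k}$ for every $k$. The constants and exponents may depend on the order of the derivative, but {\em not on $s_0$ or on the index $\ell$}. The product of a tame function and a flat one is flat. By (\ref{ds}), a flat function extends smoothly by zero across $\Sigma$, and its $C^2$ norm tends to zero as $s_0\to\infty$.

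For $\ell\ge1$ set
\begin{gather*}
\psi_\ell=\ell^2\chi(s-\ell),\qquad\gamma_\ell=(e^{\ell^2}-1)^{-1},\qquad b_\ell=\gamma_\ell(e^{\psi_\ell}-1),\\
g=\rho\Big(\sum_\ell b_\ell^2\Big)^{-1/2},\qquad\alpha_\ell=g\,b_\ell .
\end{gather*}
We have $0\le b_\ell\le1$, with $b_\ell=1$ for $|s-\ell|\le\frac12$ and $b_\ell=0$ for $|s-\ell|\ge1$. Since $\gamma_\ell e^{\psi_\ell}\le2$, the functions $s$, $\psi_\ell$, $b_\ell$, $g$, $1/g$ and $\alpha_\ell$ are tame. They obey the same kind of bounds on $([0,4]\times[-\frac12,\frac12])\setminus\Sigma$, which leaves room for small displacements of $q\in\Pi$. Define maps on $\T^2$ by
\[
w(q)=\sum_\ell\alpha_\ell(q)\Phi_\ell,\qquad U(q)=(\tau e^{ix_2},w(q)).
\]
At most two consecutive $\alpha_\ell$ are nonzero, and $\sum\alpha_\ell^2=\rho^2$. Together with (\ref{inGamma}), this gives the following properties.
\begin{itemize}
\item[\bf(P1)] For $q\in\Pi$, we have $Dw(q)\in\Gamma$ and $|Dw(q)|=\sqrt3\rho$ everywhere on $\T^2$.
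\item[\bf(P2)] $|w|\le C3^{-s/2}$, $|\partial_qw|\le C$ and $|D^2w|\le C3^{s/2}$. Setting $w=0$ on $\Sigma$ makes $w$ a Lipschitz function of $(x,q)\in\T^2\times\bar\Pi$.
\item[\bf(P3)] For $\tau\ge2$, we have $s=s_0$, $g=\rho$ and $w=\rho\Phi_{s_0}$.
\item[\bf(P4)] For $r\le|\zeta|$, the functions $s$, $g$ and $w$ do not depend on $\tau$.
\end{itemize}

\subsection{The reduced flow and its discretization}
For $a,b\in\{\tau,\zeta\}$ and small $y\in\R^2$, define $2\times2$ matrices by
\[
S_{ab}(q)=\langle\partial_aw,\partial_bw\rangle,\qquad K_{ab}(q,y)=\Big\langle\partial_aU(q),\int_0^1\partial_bU(q-\theta y)\,d\theta\Big\rangle.
\]
Then $K(q,0)=\operatorname{diag}(1,0)+S(q)$, and
\begin{equation}\label{Ky}
(K(q,y)y)_a=\langle\partial_aU(q),U(q)-U(q-y)\rangle.
\end{equation}
The matrix $3^sS$ is tame, so $S$ is flat. Put $\tilde K=\operatorname{diag}(1,3^{s(q)})K$.

\begin{lem}\label{lemB}
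There is an integer $N_1\ge2$, independent of $s_0$, such that the following hold for $q\in\Pi$ and $|y|\le s(q)^{-N_1}$:
\begin{itemize}
\item[(a)] $|s(q-y)-s(q)|\le\frac12$, and $|\psi_\ell(q-y)-\psi_\ell(q)|\le1$ for all $\ell$;
\item[(b)] $\tilde K(q,y)$ has a tame inverse;
\item[(c)] $B(q,y)=K(q,y)^{-1}K(q,0)$ is tame, and $|B-I|\le s^{N_1}|y|$.
\end{itemize}
\end{lem}

\begin{proof}
Since $s\ge3$, constants can be absorbed into powers of $s$. The function $d$ is Lipschitz and $d\ge1/s$. So, for large $N_1$, the segment from $q$ to $q-y$ avoids $\Sigma$ and $|\nabla s|\le Cs(q)^2$ on it. This and the tameness of $\psi_\ell$ give (a).

The matrix $\tilde K$ is tame, because its second row involves only those $\Phi_\ell$ with $|\ell-s|\le1$. From $\sum\alpha_\ell\partial_\zeta\alpha_\ell=\rho$ and $\sum\alpha_\ell^2=\rho^2$ we get $\sum(\partial_\zeta\alpha_\ell)^2\ge1$. Since $\det S\ge0$, it follows that
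\[
\det\tilde K(q,0)\ge3^sS_{\zeta\zeta}\ge c>0.
\]
After increasing $N_1$ we have $\det\tilde K(q,y)\ge c/2$, which proves (b). Finally, $B=\tilde K(q,y)^{-1}\tilde K(q,0)$ and $B(q,0)=I$, so (c) follows after one more increase of $N_1$.
\end{proof}

The vector field that we want to realize, up to a flat error, is
\[
X_0=(-\tau,\lambda\zeta),\qquad\lambda=\begin{cases}s^{N_1+4}\chi(\zeta/r)&\mbox{if }r>0,\\0&\mbox{if }r\le0.\end{cases}
\]
It is tame. It carries the line $\zeta=0$ into $\Sigma$ in finite time, and it strongly repels nearby points from this line until they leave the cone $|\zeta|\le r/2$.

\begin{lem}\label{lemX}
There is a flat function $f(q)$, vanishing for $\tau\le1$, such that the field
\[
X=-K(q,0)^{-1}\nabla E,\qquad\mbox{where }E=\tfrac12\tau^2+f,
\]
is tame and equals $(-\tau,0)$ for $\tau\le1$. If $s_0$ is large, then
\begin{equation}\label{XX0}
|X-X_0|\le|\zeta|\quad\mbox{on }\Pi.
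\end{equation}
\end{lem}

\begin{proof}
The vector $\omega=(\omega_\tau,\omega_\zeta)=-SX_0$ is flat, and it vanishes for $\tau\le1$ by (P4). Extend it by zero to $\Sigma$, and set
\[
f(\tau,\zeta)=\int_1^\tau\omega_\tau(\sigma,0)\,d\sigma+\int_0^\zeta\omega_\zeta(\tau,\sigma)\,d\sigma.
\]
Then
\[
\nabla f=\omega+(\zeta f_1,0),\qquad f_1=\int_0^1(\partial_\tau\omega_\zeta-\partial_\zeta\omega_\tau)(\tau,\theta\zeta)\,d\theta.
\]
By (\ref{ds}), we have $s\ge s(q)/4$ along the paths of integration. Hence $f$ and $f_1$ are flat, and both vanish for $\tau\le1$. Since $K(q,0)X_0=-(\tau,0)-\omega$, we obtain $K(q,0)(X-X_0)=-(\zeta f_1,0)$. The second component on the right is zero, so
\[
X-X_0=-\zeta\,\tilde K(q,0)^{-1}(f_1,0).
\]
This is $\zeta$ times a flat field, and the assertions follow.
\end{proof}

From now on we assume (\ref{XX0}).

\begin{lem}\label{lemY}
There are an integer $N_2\ge N_1$, independent of $s_0$, and a tame field $Y(q,h)$, defined for $q\in\Pi$ and $|h|\le s^{-N_2}$, such that $|hY|\le s^{-N_1}$ and
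\begin{equation}\label{YX}
K(q,hY)Y=-\nabla E,\qquad|Y-X|\le2s^{N_1}|h||X|^2.
\end{equation}
For $\tau\le1$ we have $Y=(-\tau,0)$, and $s$, $g$, $w$ take the same values at $q-hY$ as at $q$.
\end{lem}

\begin{proof}
Choose $N_2$ so that $2|h||X|\le s^{-N_1}$ and $|h||D_yB||X|\le\frac12$. Then $Y\mapsto B(q,hY)X(q)$ is a contraction of the ball $|Y|\le2|X(q)|$, and its fixed point satisfies (\ref{YX}). The linearized fixed point equation has an inverse of norm at most two. Implicit differentiation therefore shows that $Y$ is tame.

If $\tau\le1$, then $|h|\le1/s\le|\zeta|$, so the segment from $q$ to $q-hX=(\tau+h\tau,\zeta)$ lies in the region of (P4). Thus $K(q,hX)X=K(q,0)X$, and the fixed point is $X$.
\end{proof}

For a function $a$ of $q$, we write
\[
q^-=q-hY(q,h),\qquad a^-=a(q^-),\qquad\delta a=(a-a^-)/h,
\]
with $\delta a=X\cdot\nabla a$ when $h=0$. By (\ref{Ky}) and (\ref{YX}),
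\begin{equation}\label{tang}
\delta\tau+\langle\delta w,\partial_\tau w\rangle=-\tau-\partial_\tau f,\qquad\langle\delta w,\partial_\zeta w\rangle=-\partial_\zeta f.
\end{equation}
If $\tau\ge\frac94$, then $\tau^->2$. By (P3), $U$ is linear in $(\tau,\rho)$ there, so $\delta U$ lies in the span of $\partial_\tau U$ and $\partial_\zeta U$. It is thus determined by (\ref{tang}) and does not depend on $h$:
\begin{equation}\label{affine}
\delta\tau=X^\tau,\qquad\delta\rho=X^\zeta+\beta'(\tau)X^\tau\qquad(\tau\ge\tfrac94).
\end{equation}

\subsection{The integrand}
Equations (\ref{tang}) are the components of the implicit Euler equation that are tangent to the surface $U(\Pi)$. We now choose $F$ so that the normal components hold as well. These depend on $h$, whereas $F$ must not. This is the reason for the component
\[
\xi(t,h)=(c_1e^{ix_1},c_2e^{2ix_1}),\qquad c_1=(1+h)^{-t/h},\quad c_2=(1+4h)^{-t/h},
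\]
where $(c_1,c_2)=(e^{-t},e^{-4t})$ if $h=0$. It satisfies
\begin{equation}\label{heat}
\xi(t,h)-\xi(t-h,h)=h\Delta\xi(t,h),\qquad\partial_t\xi(t,0)=\Delta\xi(t,0).
\end{equation}
For $t>0$, the ratio $\log c_2/\log c_1=4-6h+O(h^2)$ is a smooth function of $h$ alone and is invertible near $h=0$. Hence there are $h_0>0$ and $\mathfrak h\in C^\infty(\R^2)$ such that
\begin{equation}\label{clock}
\mathfrak h(c_1,c_2)=h\qquad\mbox{for }\tfrac1{10}\le t\le4,\ 0\le h\le h_0.
\end{equation}
We write matrices in $\M^{30\times2}$ as $(P,A)$. Here $P=(P_1,P_2,P_3)\in(\C^2)^3$ corresponds to $(\xi_1,\xi_2,\eta)$, and $A$ corresponds to $w$.

\begin{thm}\label{constr}
For every sufficiently large $s_0$ there are $\kappa\in(0,\nu_0)$ and a smooth function $F$ of the form (\ref{poly}) on $\M^{30\times2}$, with bounded derivatives of every order $k\ge2$, such that the following hold.
\begin{itemize}
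\item[(a)] Let $1<\tau\le e$, $|\zeta|\le\frac1{32}$, $0\le t\le4$ and $0\le h\le\min\{h_0,\frac12s(q)^{-N_2}\}$. Assume that $t\ge\frac1{10}$ or $\tau>\frac94$. Then $u=(\xi(t,h),U(q))$ satisfies
\[
\dv DF(Du)=(\Delta\xi,\delta U),\qquad\E(u)=\tfrac12\|D\xi\|^2+E(q).
\]
\item[(b)] $DF(P,A)=(P,0)$ if $|P_3|\le1$ and $A\in\Gamma$.
\item[(c)] $F(P,A)=F_0(A)+\frac12|P|^2+\frac\kappa2|P_3|^2$ if $|P|\le4$ and $|A|\le\frac12$.
\end{itemize}
\end{thm}

\begin{proof}
{\em Step 1: a potential for the required flux.} For $|h|\le s^{-N_2}$ define
\[
\mu_\ell=\frac1h\Big(1-\frac{g^-}ge^{\psi^-_\ell-\psi_\ell}\Big),\qquad\mu_\ell'=\frac{g^-}h\big(1-e^{\psi_\ell^--\psi_\ell}\big).
\]
By Lemmas \ref{lemB}(a) and \ref{lemY}, the numerators are tame, and they vanish at $h=0$. So $\mu_\ell$ and $\mu'_\ell$ are tame, including at $h=0$. From $\gamma_\ell e^{\psi_\ell}=b_\ell+\gamma_\ell$ we obtain
\begin{equation}\label{split}
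\delta\alpha_\ell=\mu_\ell\alpha_\ell+\gamma_\ell\mu_\ell'.
\end{equation}
Take $\tilde\chi\in C_c^\infty(-2,2)$ equal to one on $[-\frac32,\frac32]$, and define $V_0(x,q,h,A)$ by
\[
V_0=-\sum_{\ell,j}\frac{\tilde\chi(s-\ell)}{|k_j^\ell|^2}\Big[\frac{\mu_\ell}2\big(|A_{\ell,j}|^2-\alpha_\ell^2\big)+\gamma_\ell\mu_\ell'\big(Z_{\ell,j}(x):A_{\ell,j}-\alpha_\ell\big)\Big].
\]
Because $\gamma_\ell\le2e^{-\ell^2}$, each derivative of $\gamma_\ell Z_{\ell,j}$ is bounded uniformly in $\ell$. Also $|k^\ell_j|^{-2}\le C3^{-s}$ in every nonzero term. Hence $V_0$ is flat, as a function of all its variables, for $A$ in bounded sets.

We evaluate $V_0$ and its partial derivatives at $A=Dw(q)(x)$. The indices $\ell$ with $|s-\ell|<2$ are distinct modulo $4$, so $A_{\ell,j}=\alpha_\ell Z_{\ell,j}$ for each of them. Moreover, $\tilde\chi(s-\ell)=1$ whenever $\delta\alpha_\ell\ne0$, by Lemma \ref{lemB}(a). Using (\ref{split}) and $|Z_{\ell,j}|=1$, we find
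\begin{equation}\label{jet}
V_0=0,\quad\partial_xV_0=0,\quad\partial_hV_0=0,\quad\partial_aV_0=\langle\delta w,\partial_aw\rangle\quad(a=\tau,\zeta).
\end{equation}
For the same indices, the block $(\ell,j)$ of $D_AV_0$ is $-\delta\alpha_\ell|k^\ell_j|^{-2}Z_{\ell,j}$, and all other blocks vanish. Therefore
\begin{equation}\label{divV}
\dv\big[D_AV_0(x,q,h,Dw(q)(x))\big]=\sum_\ell\delta\alpha_\ell\,\Phi_\ell=\delta w.
\end{equation}

Now define, for all $h\in\R$,
\[
V(x,q,h,A)=V_0\big(x,q,h\chi(hs^{N_2}),A\big)+f(q).
\]
This function is flat, so it extends smoothly across $\Sigma$. It vanishes for $\tau\le1$, where $\mu_\ell=\mu'_\ell=0$ by Lemma \ref{lemY}. It does not depend on $h$ for $\tau\ge\frac94$, since there $\mu'_\ell=0$ and $\mu_\ell=\delta\rho/\rho$, and (\ref{affine}) applies. For $|h|\le\frac12s^{-N_2}$ and $A=Dw(q)(x)$, equations (\ref{tang}) and (\ref{jet}) give
\begin{equation}\label{jet2}
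\begin{gathered}
V=f,\qquad D_AV=D_AV_0,\qquad\partial_\tau V=-\tau-\delta\tau,\\
\partial_xV=0,\qquad\partial_hV=0,\qquad\partial_\zeta V=0.
\end{gathered}
\end{equation}

{\em Step 2: recovering the parameters from the gradient.} On the open set where $P_{1,1}$, $P_2$, $P_{3,2}$ and $A$ are all nonzero, define the smooth maps
\begin{gather*}
\hat x=\big(\arg(-iP_{1,1}),\arg(-iP_{3,2})\big)\in\T^2,\qquad\hat h=\mathfrak h(|P_1|,|P_2|/2),\\
\hat\tau=|P_3|,\qquad\hat\zeta=|A|/\sqrt3-1-\beta(\hat\tau).
\end{gather*}
Let $O$ be the part of this set where $\frac12<\hat\tau<3$ and $|\hat\zeta|<\frac1{16}$. If $u$ is as in (a), then at $(P,A)=Du(x)$ we have $(\hat x,\hat\tau,\hat\zeta)=(x,\tau,\zeta)$, by (P1). All these matrices lie in a compact subset of $O$ that can be chosen independently of $s_0$. Fix $\chi_*\in C_c^\infty(O)$ equal to one near this compact set, and put
\begin{gather*}
H(P,A)=\chi_*(P,A)\,V\big(\hat x,(\hat\tau,\hat\zeta),\hat h,A\big),\\
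F(P,A)=F_0(A)+\tfrac12|P|^2+H(P,A)+\tfrac\kappa2\,\chi(|A|)\,\chi(|P|/8)\,|P_3|^2.
\end{gather*}
The function $H$ is smooth and compactly supported, and $\|H\|_{C^2}\to0$ as $s_0\to\infty$. So $F$ is strongly polyconvex when $s_0$ is large and $\kappa$ is small. We have $|A|>1$ on $\Gamma$ and on the support of $H$, and $H=0$ for $|P_3|\le1$. This proves (b) and (c).

{\em Step 3: proof of (a).} If $t\ge\frac1{10}$, then $\hat h=h$ by (\ref{clock}). Otherwise $\tau>\frac94$, and the value of $\hat h$ does not matter. In both cases (\ref{jet2}) applies. The gradient of $\hat\tau$ with respect to $P_3$ is $P_3/|P_3|=D(e^{ix_2})$. Since $F_0$ and $DF_0$ vanish on $\Gamma$, the chain rule gives $F(Du)=\frac12|D\xi|^2+E(q)$ and
\[
DF(Du)=\big(D\xi,\ -\delta\tau\,D(e^{ix_2}),\ D_AV_0\big).
\]
By (\ref{divV}), its divergence is $(\Delta\xi,\delta\tau\,e^{ix_2},\delta w)=(\Delta\xi,\delta U)$.
\end{proof}

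\begin{remk}
The exponential profile of $b_\ell$ serves to obtain (\ref{split}). A force proportional to $\alpha_\ell$ is a smooth function of the gradient, but it cannot create or remove a mode in finite time. The remaining force must know the phase $e^{ik^\ell_j\cdot x}$. The factor $\gamma_\ell$ makes this dependence compatible with the smoothness of $F$.
\end{remk}

\section{Proof of the main theorems}\label{s5}

Put $c_0=\beta'(e)/8>0$. Fix $s_0$ so large that (\ref{XX0}) and Theorem \ref{constr} hold and that $s_0^4\ge288/c_0$. Constants may now depend on $s_0$. By (\ref{XX0}), the curve
\[
\bar q(t)=(e^{1-t},0),\qquad0\le t<1,
\]
is an integral curve of $X$, and it reaches $\Sigma$ at $t=1$. We first show that the discrete orbits converge to $\bar q$ while keeping a quantified distance from $\Sigma$. Write $L=\log(1/h)$.

\begin{thm}\label{orbit}
For every small $h>0$ there are points $q_j=(\tau_j,\zeta_j)\in\Pi$, $0\le j\le J$, with $q_0=(e,0)$, $Jh\le4$ and $\tau_J\le1<\tau_{J-1}$, such that for $1\le j\le J$,
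\[
q_{j-1}=q_j-hY(q_j,h),\qquad\tfrac12h\le\tau_{j-1}-\tau_j\le3h,\qquad s(q_j)\le L^{1/2}.
\]
Moreover, $\max_{j\le J}\big(|\tau_j-e^{1-jh}|+|\zeta_j|\big)\to0$ as $h\to0$.
\end{thm}

\begin{proof}
Let $\Pi_h=\{q\,|\ 1<\tau\le e,\ |\zeta|\le\frac1{32},\ s(q)\le L^{1/2}\}$, and suppose that $q_{j-1}\in\Pi_h$. The closed ball of radius $h^{3/4}$ about $q_{j-1}$ lies in $\Pi$, and $s\le2L^{1/2}$ on it. So every tame function is bounded there by a power of $L$. For small $h$, the map $q\mapsto q_{j-1}+hY(q,h)$ is therefore a contraction of this ball. Let $q_j$ be its fixed point, and write $Y_j=Y(q_j,h)$ and $\lambda_j=\lambda(q_j)$. By (\ref{XX0}) and (\ref{YX}),
\begin{equation}\label{rough}
|q_j-q_{j-1}|\le h^{3/4},\qquad\big|Y_j-(-\tau_j,\lambda_j\zeta_j)\big|\le|\zeta_j|+h^{1/2}.
\end{equation}
In particular $-3\le Y_j^\tau\le-\frac12$. Hence there is a first index $J$ with $q_J\notin\Pi_h$, and $Jh\le4$. We must show that the orbit leaves $\Pi_h$ only by crossing $\tau=1$. All indices below are at most $J$.

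{\em Step 1: convergence.} Fix a small $\sigma>0$. Near the compact arc of $\bar q$ on which $r\ge\sigma$, the field $Y$ is smooth and $Y(\cdot,0)=X$. The local truncation error is thus $O(h^2)$. The discrete Gronwall inequality gives $|q_j-\bar q(jh)|\le C_\sigma h$, and hence $q_j\in\Pi_h$, as long as $e^{1-jh}\ge1+\sigma$.

For all later indices, $r_j=\tau_j-1\le2\sigma$. If in addition $|\zeta_j|\ge2\sigma$, then $\lambda_j=0$, and (\ref{rough}) gives $|\zeta_j-\zeta_{j-1}|\le2h|\zeta_j|$. Thus
\[
|\zeta_j|\le\max\{2\sigma,\ |\zeta_{j-1}|/(1-2h)\}.
\]
Since $Jh\le4$, we get $|\zeta_j|\le C\sigma$ for small $h$, with an absolute constant $C$. Therefore $\max|\zeta_j|\to0$. By (\ref{rough}) and Gronwall's inequality, also $\max|\tau_j-e^{1-jh}|\to0$.

{\em Step 2: the discretization error has a sign.} Let $j_0$ be the last index with $\tau_{j_0}\ge\frac94$. For $j\le j_0$, (\ref{affine}) and Taylor's formula give
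\[
\zeta_j-\zeta_{j-1}=hX^\zeta(q_j)+\tfrac12\beta''(\sigma_j)(\tau_{j-1}-\tau_j)^2,\qquad\sigma_j\in[\tau_j,\tau_{j-1}].
\]
By (\ref{XX0}), $X^\zeta(q_j)=\lambda_j'\zeta_j$ with $0\le\lambda'_j\le s_0^{N_1+4}+1$. By induction, $\zeta_j\ge0$ and
\[
\zeta_j\ge\zeta_{j-1}+\tfrac h4\,\beta''(\sigma_j)(\tau_{j-1}-\tau_j).
\]
The Riemann sums of $\beta''$ converge to $\beta'(e)$. So $\zeta_{j_0}\ge c_0h$ for small $h$.

{\em Step 3: the error is amplified.} Suppose that $j>j_0$, $\zeta_{j-1}\ge c_0h$ and $|\zeta_j|\le r_j/2$. Write $s=s(q_j)$, so that $\lambda_j=s^{N_1+4}$. We have $|X(q_j)|^2\le18+8\lambda_j^2\zeta_j^2$. Hence, by (\ref{XX0}), (\ref{YX}) and the choice of $s_0$,
\[
|Y_j^\zeta-\lambda_j\zeta_j|\le|\zeta_j|+16s^{N_1}h\lambda_j^2\zeta_j^2+36s^{N_1}h\le2|\zeta_j|+\tfrac18\lambda_j\zeta_{j-1}.
\]
Since $h\lambda_j$ is uniformly small, this first gives $\zeta_j\ge\frac34\zeta_{j-1}$, and then $Y_j^\zeta\ge\frac12\lambda_j\zeta_{j-1}$. Thus $\zeta_j\ge e^{h\lambda_j/4}\zeta_{j-1}$. As $s\ge1/r_j$ and $r_{j-1}-r_j\le3h$,
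\[
h\lambda_j\ge\tfrac13(r_{j-1}-r_j)r_j^{-4}\ge\tfrac19\big(r_j^{-3}-r_{j-1}^{-3}\big).
\]
By induction, as long as the orbit stays in the cone $|\zeta|\le r/2$,
\[
1\ge\zeta_j\ge c_0h\exp\big((r_j^{-3}-1)/36\big),\qquad\mbox{and so}\quad r_j\ge cL^{-1/3}.
\]
At these points $s\le s_0+CL^{1/3}$, so they belong to $\Pi_h$ by Step 1. Consequently there is a first index $j_1\le J$ with $|\zeta_{j_1}|>r_{j_1}/2$. The last step has length at most $h^{3/4}$ and $\zeta_{j_1-1}>0$. Hence $\zeta_{j_1}\ge\frac c4L^{-1/3}$.

{\em Step 4: the orbit stays away from $\Sigma$.} If $\zeta_{j-1}\ge h^{1/4}$, then $\zeta_j\ge h^{1/2}$, and (\ref{rough}) gives $Y_j^\zeta\ge-2\zeta_j$. That is, $\zeta_j\ge\zeta_{j-1}/(1+2h)$. By induction,
\[
\zeta_j\ge\tfrac c4\,e^{-8}L^{-1/3}\qquad(j_1\le j\le J).
\]
By (\ref{ds}), $s(q_J)\le s_0+CL^{1/3}\le L^{1/2}$. By Step 1, $|\zeta_J|\le\frac1{32}$. Since $q_J\notin\Pi_h$, we conclude that $\tau_J\le1$.
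\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $(m,n)=(30,2)$, take $F$ from Theorem \ref{constr}. For larger $m$ or $n$, apply this function to the upper left $30\times2$ block and add half the sum of the squares of the other entries. The maps below are then regarded as independent of $x_3,\dots,x_n$ and are completed by zero components. This changes none of the equations that they satisfy, and Section \ref{s3} applies in all dimensions. Define
\[
\bar u(t)=\big(\xi(t,0),\,e^{1-t}e^{ix_2},\,\bar w(t)\big),\qquad\bar w(t)=\begin{cases}w(\bar q(t))&\mbox{if }t<1,\\0&\mbox{if }t\ge1,\end{cases}
\]
and $u_0=\bar u(0)$. By (P2), $\bar u$ is Lipschitz. It is smooth for $t\ne1$, and $u_0$ is a trigonometric polynomial.

(a) With $q_j$ from Theorem \ref{orbit}, set
\[
u_j=\begin{cases}\big(\xi(jh,h),\,U(q_j)\big)&\mbox{if }j\le J,\\ \big(\xi(jh,h),\,(1+h)^{J-j}\tau_Je^{ix_2},\,w(q_J)\big)&\mbox{if }j>J.\end{cases}
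\]
We claim that $u_j-u_{j-1}=h\dv DF(Du_j)$ for all $j\ge1$. For $j<J$ this follows from (\ref{heat}) and Theorem \ref{constr}(a). Its hypotheses hold because $hs(q_j)^{N_2}\to0$ uniformly, and because $jh<\frac1{10}$ implies $\tau_j\ge e-\frac3{10}>\frac94$. For $j\ge J$ the claim follows from Theorem \ref{constr}(b), since Lemma \ref{lemY} gives $\tau_{J-1}=(1+h)\tau_J$ and $w(q_{J-1})=w(q_J)$.

The gradients $Du_j$ are bounded uniformly in $j$ and $h$. By (P2),
\[
h\sup_j\|D^2u_j\|_{L^\infty}^2\le Ce^{-L}\,3^{\sqrt L}\to0.
\]
Corollary \ref{step} and induction show that, for small $h$, $u_j$ is the unique minimizer in (\ref{MM}) for every $j$.

By Theorem \ref{orbit} and (P2), $u_j-\bar u(jh)\to0$ uniformly for $j\le J$. Also $Jh\to1$ and $q_J\to(1,0)$, so $w(q_J)\to0$ uniformly. The remaining amplitudes are implicit Euler approximations of decaying exponentials, which converge uniformly on the half-line. This proves (a).

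(b) For $t<1$, Theorem \ref{constr}(a) with $h=0$ shows that $\bar u$ solves (\ref{GF}). For $t>1$ we have $\bar w=0$, so Theorem \ref{constr}(c) applies. The flux $DF_0(0)$ is constant, and therefore
\[
\partial_t\bar u-\dv DF(D\bar u)=\big(0,\ \kappa e^{1-t}e^{ix_2},\ 0\big).
\]

(c) Let $q^\epsilon=(\tau,\zeta)$ solve $q'=X(q)$ with $q(0)=(e,\epsilon)$. We follow it while $\tau\ge1$ and $|\zeta|\le\frac1{32}$. By (\ref{XX0}),
\[
|\tau'+\tau|\le|\zeta|,\qquad|\zeta'-\lambda\zeta|\le|\zeta|.
\]
Thus $-3\le\tau'\le-\frac12$ and $\zeta\ge\epsilon e^{-t}$, so the curve stays away from $\Sigma$. We argue as in Step 1 above. By continuous dependence, $q^\epsilon\to\bar q$ on the arc where $r\ge\sigma$. Afterwards $\zeta'\le\zeta$ whenever $\zeta\ge2\sigma$. Hence $\sup\zeta\to0$ as $\epsilon\to0$, and the curve reaches $\tau=1$ at a time $t_\epsilon\to1$.

For $t\le t_\epsilon$ put $u^\epsilon=(\xi(t,0),U(q^\epsilon(t)))$, and for $t\ge t_\epsilon$ put
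\[
u^\epsilon=\big(\xi(t,0),\,e^{t_\epsilon-t}e^{ix_2},\,w(q^\epsilon(t_\epsilon))\big).
\]
This function is smooth across $t_\epsilon$, because $X=(-\tau,0)$ and $\partial_\tau w=0$ for $\tau\le1$. It solves (\ref{GF}) by Theorem \ref{constr}(a) and (b). By (P3), its datum is $u_0+\epsilon(0,0,\Phi_{s_0})$. The gradient bound and the uniform convergence follow from (P1) and (P2), as in (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) For $t<1$ close to one, we have $\rho=1$ and hence $|D\bar w|=\sqrt3$ everywhere. On the other hand $\bar w(1)=0$, and the other components are smooth across $t=1$. This proves the first assertion. Since $f$ is flat, Theorem \ref{constr}(a), (c) and Theorem \ref{well} give
\[
\lim_{t\uparrow1}\E(\bar u(t))-\E(\bar u(1))=-F_0(0)-\frac\kappa2\ge\nu_0>0.
\]

(b) The function $\bar u$ is a weak solution on $[0,1]$ and satisfies the energy identity for $t_2<1$. For uniqueness, apply Lemma \ref{ws} on $[0,T]$ for each $T<1$, and use continuity in $L^2$ at $t=1$.

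(c) Let $u^*=\bar u$ for $t\le1$, and
\[
u^*(t)=\big(\xi(t,0),\ e^{(1+\kappa)(1-t)}e^{ix_2},\ 0\big)\qquad(t\ge1).
\]
By Theorem \ref{constr}(c), this is a smooth solution on $[1,\infty)$. As $u^*$ is Lipschitz, it is a global weak solution. It satisfies the energy identity on $[0,1)$ and on $[1,\infty)$, and its energy jumps down at $t=1$. So (\ref{EI}) holds for all $t_1<t_2$. Any weak solution with datum $u_0$ and this property agrees with $u^*$ on $[0,1]$ by (b), and then on $[1,\infty)$ by Lemma \ref{ws} started at $t=1$. Since $\kappa>0$, we have $u^*(t)\ne\bar u(t)$ for every $t>1$.
\end{proof}

\end{document}
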